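\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\Ga}{\Gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ov}{\overline}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
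\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Cohomological invariants of curves in degree three]
{On degree three invariants and integral codimension two cycles of the moduli stack of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Picard group of the moduli stack $\cM_g$ and its cohomological invariants of degree at most two are known. We determine the next groups for $6\le g\le 15$, over any field of characteristic zero: every cohomological invariant of degree three is constant, and $\CH^2(\cM_g)\cong\ZZ^2\oplus\ZZ/12$. We also prove analogues of the strong Franchetta theorem for $K_2$ of the generic curve, for $3\le g\le 14$, and for zero-cycles on its square, for $6\le g\le 14$.
\end{abstract}

\maketitle
\tableofcontents

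\section{Introduction}

All fields in this paper have characteristic zero, and Chow groups have integer coefficients. Let $\cM_{g,n}$ be the moduli stack of smooth curves of genus $g\ge3$ with $n$ marked points, and let $M_{g,n}$ be its coarse moduli space over $\CC$. Write $\pi$ for the universal curve, $\la_i$ for the Chern classes of the Hodge bundle $\EE=\pi_*\om_\pi$, and $\psi_1,\dots,\psi_n$ for the cotangent classes. Harer's computation of the second homology of the mapping class group \cite{Har} leads to the following three facts over $\CC$:
\begin{enumerate}
\item The group $\CH^1(\cM_{g,n})$ is free with basis $\la_1,\psi_1,\dots,\psi_n$ \cite{AC}.
\item The Brauer group of $\cM_{g,n}$ is zero for $g\ge4$ \cite[Theorem 4.1]{FP}.
\item The canonical class generates the group of rational points of the Picard scheme of the generic curve. This is the strong Franchetta theorem \cite{Mes,Sch}.
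\end{enumerate}

The second fact is a statement about cohomological invariants in the sense of Pirisi \cite{Pir}. Let $k$ be a field and $A$ a torsion Galois module over $k$. An invariant of degree $i$ assigns a class in $H^i(L,A)$ to each $n$-pointed curve of genus $g$ over each extension $L/k$, compatibly with field extension and specialization. These invariants form a group $\Inv^i(\cM_{g,n,k},A)$, and those coming from $H^i(k,A)$ are called constant. Invariants of degree one and two are governed by the Picard group and the Brauer group. In degree three they are tied to cycles of codimension two, so the next step is the following problem.

\begin{question}
\label{question}
What is the group $\CH^2(\cM_{g,n,k})$? Does $\cM_{g,n,k}$ have a nonconstant cohomological invariant of degree three?
\end{question}

Earlier work on this question uses explicit presentations of the stack in low genus. Integral Chow rings were computed by Vistoli \cite{Vis} in genus $2$, and by Di Lorenzo--Fulghesu--Vistoli \cite{DFV} for nonhyperelliptic curves of genus $3$. Pernice \cite{Per} treated stable curves of genus $3$ after inverting $6$. Invariants of hyperelliptic curves were computed by Pirisi \cite{Pir2} and Di Lorenzo \cite{DL}. More is known with rational coefficients: the Chow ring of $\cM_g$ is tautological for $g\le9$ (see \cite{CL}), and Lu \cite[Theorem 1.4]{Lu} used a decomposition of the diagonal to show that $\CH^2(\ov M_{g,n})_\QQ$ is tautological when $\ov M_{g,n}$ is rationally connected. Rational coefficients, however, detect neither torsion nor cohomological invariants. To our knowledge, neither part of Question \ref{question} had been answered for any $g\ge6$.

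Our main result answers both parts when $g\ge 6$ and $M_{g,n}$ is rationally connected, by which we mean that its smooth projective models are. Put
$$\tau:=\la_1^2-2\la_2,\qquad \nu:=c_2(\pi_*\om_\pi^{\otimes2}).$$

\begin{theorem}
\label{main}
Suppose that $g\ge6$ and that $M_{g,n}$ is rationally connected. Let $k$ be any field of characteristic zero.
\begin{enumerate}
\item We have
$$\CH^2(\cM_{g,n,k})=(\ZZ/12)\,\tau\oplus\ZZ\la_2\oplus\ZZ\nu\oplus\bigoplus_{i}\ZZ\la_1\psi_i\oplus\bigoplus_{i\le j}\ZZ\psi_i\psi_j.$$
\item We have $\Inv^3(\cM_{g,n,k},A)=H^3(k,A)$ for $A=\QQ/\ZZ(2)$, for $A=\mu_m^{\otimes2}$ with $m\ge1$, and for $A=\mu_p^{\otimes j}$ with $p$ prime and $j\in\ZZ$.
\end{enumerate}
\end{theorem}

The hypothesis holds for $n\le b(g)$, with $b(g)$ as in the table below. For $g=15$ this is due to Bruno--Verra \cite{BV}. In the other cases $M_{g,n}$ is unirational by the work of many authors; see \cite[Theorem 1.1 and Table 1]{KT}.
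$$\begin{array}{c|cccccccccc}
g&6&7&8&9&10&11&12&13&14&15\\ \hline
b(g)&15&11&11&9&5&6&4&3&2&0
\end{array}$$
In particular, Theorem \ref{main} applies to $\cM_g$ for $6\le g\le15$.

Our proof uses no presentation of the stack. It compares motivic cohomology of weight two with the integral stable cohomology of the mapping class group, following the method of Colliot-Th\'el\`ene--Raskind \cite{CR} for torsion cycles and of Colliot-Th\'el\`ene--Voisin \cite{CV} for unramified cohomology. This comparison works in every genus $g\ge6$, and gives the following result.

\begin{theorem}
\label{all genera}
Suppose that $g\ge6$ and $n\ge0$.
\begin{enumerate}
\item For any field $k$ of characteristic zero, the torsion subgroup of $\CH^2(\cM_{g,n,k})$ is cyclic of order $12$, generated by $\tau$.
\item The group $T\subset\CH^2(\cM_{g,n,\CC})$ of classes vanishing in $H^4(\cM_{g,n},\ZZ)$ is torsion-free, and $\CH^2(\cM_{g,n,\CC})$ is the direct sum of $T$ and the group displayed in Theorem \ref{main}(1).
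\item We have $\Inv^3(\cM_{g,n,\CC},\ZZ/m)\cong T/mT$ for every $m\ge1$.
\end{enumerate}
\end{theorem}

Rational connectedness is used only to show that $T=0$, through the theorem of Bloch--Srinivas \cite{BS}. We do not know whether $T=0$ without it, so Question \ref{question} is not fully settled here for $g\ge16$.

We also obtain two analogues of the strong Franchetta theorem. For a smooth variety $X$ with function field $F$, let $H^0(X,\cK_2)\subset K_2(F)$ be the subgroup of elements with trivial tame symbol along every prime divisor of $X$.

\begin{theorem}
\label{Franchetta}
Let $C$ be the generic curve of genus $g\ge3$, defined over $K=\CC(M_g)$, and let $K_C$ be its canonical class.
\begin{enumerate}
\item If $6\le g\le14$, then $\CH_0(C\times_KC)$ is free with basis $K_C\times K_C$ and $\Delta_*K_C$, where $\Delta$ is the diagonal.
\item If $3\le g\le14$, then $K_2(K)\to H^0(C,\cK_2)$ is an isomorphism. For every $g\ge3$, it is injective with uniquely divisible cokernel.
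\end{enumerate}
\end{theorem}

By part (1), the zero-cycles of degree zero on $C\times_KC$ are exactly the multiples of the Faber--Pandharipande cycle $K_C\times K_C-(2g-2)\Delta_*K_C$, which Green--Griffiths \cite{GG1} showed to have infinite order. The closest result to part (2) is the theorem of Collino \cite{Col} and Green--Griffiths \cite{GG2} that the regulator on $K_2$ of a very general curve has torsion image. The regulator is not known to be injective, so this does not determine the group itself.

The paper is laid out as follows. Section \ref{Section: topology} describes the algebraic classes in $H^4(\cM_{g,n},\ZZ)$. Section \ref{Section: torsion} proves Theorem \ref{all genera}, and Section \ref{Section: RC} deduces Theorem \ref{main}. Theorem \ref{Franchetta} is proved in Section \ref{Section: Franchetta}.

\section{Connection with the stable mapping class group}
\label{Section: topology}

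This section collects the topological input, which is summarized in Theorem \ref{topology}.

We first replace the stack by a variety. Let $\mathcal E$ be the vector bundle on $\cM_{g,n}$ with fiber $H^0(C,\om_C(\sum p_i)^{\otimes3})$, and let $r$ be its rank. Let $Y=Y_{g,n}$ be the open substack of the total space of $\mathcal E^{\oplus(r+3)}$ where the $r+3$ sections span the fiber. These sections embed the curve in $\PP^{r+2}$, so $Y$ is a $\mathbb G_m$-torsor over a locally closed subscheme of a Hilbert scheme of pointed curves. Hence $Y$ is a smooth, geometrically integral, quasi-projective variety over $\QQ$. Its complement in the vector bundle has codimension $4$. It therefore has the following properties:
\begin{enumerate}
\item[(Y1)] $\CH^2(\cM_{g,n,k})=\CH^2(Y_k)$, by \cite{EG}.
\item[(Y2)] $\Inv^3(\cM_{g,n,k},A)$ is the group of classes in $H^3(k(Y),A)$ that are unramified along every prime divisor of $Y_k$, by \cite{Pir}.
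\item[(Y3)] In degrees at most $5$, the homology and cohomology of $Y(\CC)$ agree with those of the stack $\cM_{g,n,\CC}$.
\item[(Y4)] $Y_\CC$ is birational to the product of $M_{g,n}$ and an affine space, since the general curve has no automorphisms.
\end{enumerate}

Let $\Ga_{g,b}$ be the mapping class group of a surface of genus $g$ with $b$ boundary components, and put $\Ga_g=\Ga_{g,0}$ and $\Ga_\infty=\varinjlim\Ga_{g,1}$. The stack $\cM_{g,\CC}$ has the homotopy type of $B\Ga_g$. Below, $\ka_i$ always denotes the Miller--Morita--Mumford class pulled back from $\cM_g$. We use the following known results.

\begin{theorem}
\label{stable}
With integer coefficients unless stated otherwise, the following hold.
\begin{enumerate}
\item \textup{(\cite[Section 1.3]{RW})} Let $g\ge6$. The map $H_i(\Ga_{g,b})\to H_i(\Ga_g)$ is bijective for $i\le4$ and surjective for $i=5$. The map $H_i(\Ga_{g,1})\to H_i(\Ga_\infty)$ is bijective for $i\le3$ and surjective for $i=4$. It is bijective for $i=4$ if $g\ge7$.
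\item \textup{(\cite{Har,AC,Ebe})} We have $H_1(\Ga_\infty)=0$, $H_2(\Ga_\infty)\cong\ZZ$ and $H_3(\Ga_\infty)\cong\ZZ/12$. The class $\la_1=\ka_1/12$ generates $H^2(\Ga_\infty)$.
\item \textup{(\cite{MW})} The classes $\ka_1^2$ and $\ka_2$ form a basis of $H^4(\Ga_\infty,\QQ)$.
\item \textup{(\cite{GMT})} The largest integer dividing $\ka_2$ in $H^4(\Ga_\infty)/\tor$ is $2$.
\end{enumerate}
\end{theorem}

The Grothendieck--Riemann--Roch computation of \cite{Mum} gives $\operatorname{ch}_2(\EE)=0$, $c_1(\pi_*\om_\pi^{\otimes2})=13\la_1$ and $\operatorname{ch}_2(\pi_*\om_\pi^{\otimes2})=\ka_2/2$. So in the rational Chow ring of $\cM_{g,\QQ}$ we have
\begin{equation}
\label{GRR}
\tau=0,\qquad \la_2=\frac{\ka_1^2}{288},\qquad \nu=169\la_2-\frac{\ka_2}{2}.
\end{equation}
Integral relations among the Hodge classes are studied in general in \cite{Ord}. We only need the following case, which has a short direct proof.

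\begin{lemma}
\label{order}
For $g\ge6$, the torsion subgroup of $H^4(\Ga_g,\ZZ)$ is cyclic of order $12$, generated by $\tau$.
\end{lemma}

\begin{proof}
The torsion subgroup is $\ZZ/12$ by Theorem \ref{stable}(1),(2), and it contains $\tau$ by \eqref{GRR}. We have $\tau=-c_2(\EE\oplus\EE^\vee)$. Topologically, $\EE\oplus\EE^\vee$ is the flat bundle given by the action of $\Ga_g$ on the first cohomology of the surface. Stabilization adds a trivial summand to this bundle and induces an isomorphism on the torsion of $H^4$. Hence we may assume $g=7$.

Let $\ZZ/m$ act on a curve $C$ of genus $7$, with characters $a_1,\dots,a_7\in\ZZ/m$ on $H^0(C,\om_C)$. The pullback of $\tau$ to $H^4(\ZZ/m,\ZZ)\cong\ZZ/m$ is $\sum a_i^2$ times a generator. We consider two such actions.

First let $C$ be the curve $y^3=x^9-1$, with $\ZZ/3$ acting on $y$. The quotient is rational, so each $a_i=\pm1$. Next let $C$ be the curve $y^2=x(x^{14}-1)$, with the automorphism $(x,y)\mapsto(-x,\sqrt{-1}\,y)$ of order $4$. Its square is the hyperelliptic involution, so again each $a_i=\pm1$. In both cases $\sum a_i^2=7$ is a unit modulo $m$. Therefore the order of $\tau$ is divisible by $3$ and by $4$.
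\end{proof}

\begin{lemma}
\label{lattice}
Let $g\ge6$, and let $R_g\subset H^4(\Ga_g,\ZZ)$ be the group of classes whose rational image lies in $\QQ\ka_1^2+\QQ\ka_2$. Then $R_g=(\ZZ/12)\,\tau\oplus\ZZ\la_2\oplus\ZZ\nu$.
\end{lemma}

\begin{proof}
By Theorem \ref{stable}(1) and the universal coefficient theorem, the map
$$H^4(\Ga_\infty,\ZZ)\to H^4(\Ga_{g,1},\ZZ)\cong H^4(\Ga_g,\ZZ)$$
is injective with torsion-free cokernel. By Theorem \ref{stable}(3), its image is $R_g$. So $R_g/\tor$ is the lattice $L:=H^4(\Ga_\infty,\ZZ)/\tor$. By \eqref{GRR} it contains $\la_2$ and $\nu$, which span the same subgroup as $\la_2$ and $\ka_2/2$.

Let $x=a\la_2+b\ka_2\in L$ with $a,b\in\QQ$. Choose $z\in H_2(\Ga_{g,1},\ZZ)$ with $\langle\ka_1,z\rangle=12$. Let $w\in H_4(\Ga_\infty,\ZZ)$ be the image of $z\times z$ under the boundary connected sum $\Ga_{g,1}\times\Ga_{g,1}\to\Ga_{2g,1}$. Under this map, $\ka_i$ pulls back to $\ka_i\otimes1+1\otimes\ka_i$ \cite{Mil}. Hence $\langle\ka_2,w\rangle=0$ and $\langle\ka_1^2,w\rangle=288$, which gives $a=\langle x,w\rangle\in\ZZ$. It follows that $b\ka_2\in L$, so $2b\in\ZZ$ by Theorem \ref{stable}(4). Thus $\la_2$ and $\nu$ form a basis of $L$, and Lemma \ref{order} gives the torsion.
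\end{proof}

We now add the marked points.

\begin{theorem}
\label{topology}
Suppose that $g\ge6$ and $n\ge0$.
\begin{enumerate}
\item We have $H_1(Y(\CC),\ZZ)=0$, $H_2(Y(\CC),\ZZ)\cong\ZZ^{n+1}$ and $H_3(Y(\CC),\ZZ)\cong\ZZ/12$. The classes $\la_1,\psi_1,\dots,\psi_n$ form a basis of $H^2(Y(\CC),\ZZ)$.
\item The cycle class map $\cl:\CH^2(Y_\CC)\to H^4(Y(\CC),\ZZ)$ has torsion-free cokernel, and its image is
$$R_{g,n}:=(\ZZ/12)\,\tau\oplus\ZZ\la_2\oplus\ZZ\nu\oplus\bigoplus_{i}\ZZ\la_1\psi_i\oplus\bigoplus_{i\le j}\ZZ\psi_i\psi_j.$$
\end{enumerate}
\end{theorem}

\begin{proof}
We argue as in \cite{BT}. The $n$ cotangent lines define a map of homotopy types $\cM_{g,n,\CC}\to(\CC\PP^\infty)^n$ with homotopy fiber $B\Ga_{g,n}$. Together with the forgetful map, they give a map
$$\cM_{g,n,\CC}\to B\Ga_g\times(\CC\PP^\infty)^n$$
over $(\CC\PP^\infty)^n$, which is $B\Ga_{g,n}\to B\Ga_g$ on fibers. By Theorem \ref{stable}(1) and the relative Serre spectral sequence, it is an isomorphism on homology in degrees at most $4$. The same then holds for cohomology. The K\"unneth formula gives (1), and also
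$$H^4(Y(\CC),\ZZ)=H^4(\Ga_g,\ZZ)\oplus\bigoplus_{i}\ZZ\la_1\psi_i\oplus\bigoplus_{i\le j}\ZZ\psi_i\psi_j.$$
By Lemma \ref{lattice}, $R_{g,n}$ consists of all classes that are rationally polynomials in the $\ka$ and $\psi$ classes. In particular, the quotient by $R_{g,n}$ is torsion-free.

The generators of $R_{g,n}$ are algebraic. If $g\ge7$, then $R_{g,n}$ is all of $H^4(Y(\CC),\ZZ)$, and (2) follows. If $g=6$, we use that $H^4(\ov\cM_{g,n},\QQ)$ is spanned by tautological classes \cite[Theorem 1.5(1)]{CLP}. Every cycle on $\cM_{g,n,\CC}$ extends to $\ov\cM_{g,n,\CC}$, so its class lies in $R_{g,n}$.
\end{proof}

\section{Torsion cycles and invariants in arbitrary genus}
\label{Section: torsion}

We now prove Theorem \ref{all genera}. In this section $g\ge6$, and $k$ is any field of characteristic zero.

Write $H^i_M$ for motivic cohomology, so that $H^4_M(Y_k,\ZZ(2))=\CH^2(Y_k)$. The Bockstein sequence reads
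\begin{equation}
\label{Bockstein}
0\to H^3_M(Y_k,\ZZ(2))\otimes\QQ/\ZZ\to H^3_M(Y_k,\QQ/\ZZ(2))\to\CH^2(Y_k)_\tor\to0.
\end{equation}
By the Merkurjev--Suslin theorem \cite{MS} and \cite{SV}, the complex $\ZZ/m(2)$ is the truncation in degrees at most $2$ of the derived pushforward of $\mu_m^{\otimes2}$ from the \'etale site to the Zariski site. Using (Y2), we obtain the exact sequence (see also \cite{BO,Kah})
\begin{multline}
\label{BO}
0\to H^3_M(Y_k,\ZZ/m(2))\to H^3_\et(Y_k,\mu_m^{\otimes2})\to\Inv^3(\cM_{g,n,k},\mu_m^{\otimes2})\\
\to\CH^2(Y_k)/m\to H^4_\et(Y_k,\mu_m^{\otimes2}).
\end{multline}
Its direct limit over $m$ is a similar sequence with coefficients $\QQ/\ZZ(2)$. The Merkurjev--Suslin theorem also shows that $H^2(F,\QQ/\ZZ(2))$ is divisible for any field $F$, so that
\begin{equation}
\label{m-torsion}
H^3(F,\mu_m^{\otimes2})=H^3(F,\QQ/\ZZ(2))[m].
\end{equation}

\begin{lemma}
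\label{constants}
For any torsion Galois module $A$ over $k$, the map $H^3(k,A)\to H^3(k(Y),A)$ is injective.
\end{lemma}

\begin{proof}
The curve $y^2=x^{2g+1}+1$ has a rational point, so it has infinitely many points over $k((t))$. Hence $Y$ has a $k((t))$-point. Since $Y$ is smooth and geometrically integral, such points are Zariski dense. A class that vanishes over $k(Y)$ vanishes on a dense open subset of $Y_k$, and therefore over $k((t))$. Finally, $H^3(k,A)\to H^3(k((t)),A)$ is injective, because the corresponding map of absolute Galois groups has a section.
\end{proof}

The next proposition bounds the torsion from above by topology. The class $\tau$ attains this bound, and as a result the \'etale cohomology of $Y_k$ contributes no nonconstant invariant.

\begin{proposition}
\label{torsion}
We have $\CH^2(Y_k)_\tor=(\ZZ/12)\,\tau$. Moreover, the image of $H^3_\et(Y_k,\QQ/\ZZ(2))$ in $\Inv^3(\cM_{g,n,k},\QQ/\ZZ(2))$ consists of the constant invariants.
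\end{proposition}

\begin{proof}
Put $H=H^3_\et(Y_k,\QQ/\ZZ(2))$, and let $H_0\subset H$ be the image of $H^3(k,\QQ/\ZZ(2))$. Let $N\subset H$ be the kernel of restriction to $k(Y)$. By \eqref{BO} we have $N=H^3_M(Y_k,\QQ/\ZZ(2))$. By \eqref{Bockstein} we have $\CH^2(Y_k)_\tor=N/P$, where $P=H^3_M(Y_k,\ZZ(2))\otimes\QQ/\ZZ$. By Lemma \ref{constants}, $N\cap H_0=0$.

Let $\Lambda\subset\Pic(Y_k)$ be the free group spanned by $\la_1,\psi_1,\dots,\psi_n$, and put $\ov H^q=H^q_\et(Y_{\bar k},\QQ/\ZZ(2))$. By Theorem \ref{topology}(1) and the comparison theorem,
$$\ov H^1=0,\qquad \ov H^2=\Lambda\otimes\QQ/\ZZ(1),\qquad |\ov H^3|=12,$$
where the middle equality is Galois equivariant. Let $H_1$ be the kernel of $H\to\ov H^3$. The Hochschild--Serre spectral sequence gives an injection
$$H_1/H_0\hookrightarrow H^1(k,\ov H^2)=\Lambda\otimes k^\times\otimes\QQ/\ZZ.$$

Let $P'\subset H_1$ be generated by the images of the cup products $(a)\cup c_1(\mathcal L)\in H^3_\et(Y_k,\mu_m^{\otimes2})$, for $a\in k^\times$, $\mathcal L\in\Lambda$ and $m\ge1$. The spectral sequence is multiplicative, so $P'$ maps onto $H^1(k,\ov H^2)$. Hence $H_1=H_0+P'$. Each of these cup products is the reduction of a product of classes in $H^1_M(k,\ZZ(1))$ and $H^2_M(Y_k,\ZZ(1))$. Thus $P'\subset P\subset N$, and therefore $N\cap H_1=P'$. We obtain maps
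\begin{equation}
\label{squeeze}
\CH^2(Y_k)_\tor\twoheadleftarrow N/P'\hookrightarrow\ov H^3.
\end{equation}

By \eqref{GRR}, the class $\tau\in\CH^2(Y_k)$ is torsion. If $d\tau=0$, then this relation holds over a finitely generated subfield of $k$, and hence over $\CC$. Theorem \ref{topology}(2) then gives $12\mid d$. So the order of $\tau$ is at least $|\ov H^3|$. It follows that both maps in \eqref{squeeze} are bijective, and that $\tau$ is a generator of order $12$.

In particular $N\to\ov H^3$ is surjective. Hence $H=N+H_1=N+H_0$, which is the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all genera}]
Part (1) is contained in Proposition \ref{torsion}. Now take $k=\CC$. Since $12\tau=0$ in $\CH^2(Y_\CC)$, the subgroup generated by $\tau$, $\la_2$, $\nu$, $\la_1\psi_i$ and $\psi_i\psi_j$ maps isomorphically onto $R_{g,n}$. By Theorem \ref{topology}(2), we get $\CH^2(Y_\CC)\cong R_{g,n}\oplus T$. All the torsion lies in the first summand, which proves (2).

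By Proposition \ref{torsion} and \eqref{m-torsion}, the map from $H^3_\et(Y_\CC,\mu_m^{\otimes2})$ to the group of invariants is zero. So \eqref{BO} identifies $\Inv^3(\cM_{g,n,\CC},\ZZ/m)$ with the kernel of
$$R_{g,n}/m\oplus T/m\to H^4(Y(\CC),\ZZ)/m\subset H^4(Y(\CC),\ZZ/m).$$
This map is zero on $T/m$. It is injective on $R_{g,n}/m$, since $H^4(Y(\CC),\ZZ)/R_{g,n}$ is torsion-free. This proves (3).
\end{proof}

\section{Rational connectedness and the proof of the main theorem}
\label{Section: RC}

It remains to show that $T=0$ in the rationally connected case, and to pass from $\CC$ to an arbitrary field. We use the following consequence of the decomposition of the diagonal.

\begin{theorem}[{\cite[Theorem 1]{BS} and \cite{Mur}}]
\label{BS}
Let $X$ be a smooth projective complex variety with $\CH_0(X)=\ZZ$. Then the Abel--Jacobi map $\CH^2(X)_{\hom}\to J^3(X)$ is an isomorphism.
\end{theorem}

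The next proposition extends this to open varieties. For $\cM_{g,n}$, its conclusion can also be obtained from \cite[Theorem 1.4]{Lu}.

\begin{proposition}
\label{open}
Let $U$ be a smooth quasi-projective complex variety that is rationally connected and satisfies $H^3(U,\QQ)=0$. Then $\CH^2(U)_\QQ\to H^4(U,\QQ)$ is injective.
\end{proposition}

\begin{proof}
Choose a smooth projective compactification $X$ of $U$ whose boundary is a simple normal crossing divisor. Let $D$ be the disjoint union of the boundary components, with the natural map $j:D\to X$. By \cite[Corollaire 8.2.8]{Del}, the sequence
\begin{equation}
\label{Gysin}
H^{i-2}(D,\QQ)(-1)\xrightarrow{j_*}H^i(X,\QQ)\to H^i(U,\QQ)
\end{equation}
is exact for every $i$.

Suppose that $a\in\CH^2(U)_\QQ$ is homologically trivial, and extend it to $a'\in\CH^2(X)_\QQ$. Polarizable Hodge structures are semisimple, so \eqref{Gysin} shows that $\cl(a')$ is the pushforward of a Hodge class in $H^2(D,\QQ)$. This is the class of a $\QQ$-divisor by the Lefschetz $(1,1)$ theorem. After subtracting the pushforward of this divisor, we may assume $\cl(a')=0$.

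For $i=3$, the map $j_*$ in \eqref{Gysin} is surjective. Hence so is $j_*:\Pic^0(D)\to J^3(X)$. Since $X$ is rationally connected, Theorem \ref{BS} gives $a'\in j_*\Pic^0(D)_\QQ$. Therefore $a=a'|_U=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The variety $Y_\CC$ is rationally connected by (Y4), and $H^3(Y(\CC),\QQ)=0$ by Theorem \ref{topology}(1). So $T$ is torsion by Proposition \ref{open}. It is also torsion-free by Theorem \ref{all genera}(2). Hence $T=0$, which proves (1) for $k=\CC$.

Next let $k$ be finitely generated over $\QQ$, and embed it in $\CC$. As for any field extension, the kernel of $\CH^2(Y_k)\to\CH^2(Y_\CC)$ is torsion. It is therefore zero by Theorem \ref{all genera}(1). The map is also surjective, since the generators are defined over $\QQ$. This proves (1) for such $k$. The general case follows by taking the direct limit over finitely generated subfields.

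By (1) and the comparison theorem, the composition
$$\CH^2(Y_k)/m\to H^4_\et(Y_k,\mu_m^{\otimes2})\to H^4_\et(Y_{\bar k},\mu_m^{\otimes2})$$
is identified with the injection $R_{g,n}/m\to H^4(Y(\CC),\ZZ/m)$. So the last map of \eqref{BO} is injective for every $m$. In the limit, we find that every invariant with coefficients $\QQ/\ZZ(2)$ comes from $H^3_\et(Y_k,\QQ/\ZZ(2))$. Proposition \ref{torsion} and Lemma \ref{constants} now give (2) for $A=\QQ/\ZZ(2)$. The case $A=\mu_m^{\otimes2}$ follows from \eqref{m-torsion}.

Finally, let $A=\mu_p^{\otimes j}$. Over $k'=k(\mu_p)$ we have $A\cong\mu_p^{\otimes2}$, so any invariant $\alpha$ becomes constant over $k'$. By corestriction, $[k':k]\alpha$ is constant. Since $[k':k]$ is prime to $p$, so is $\alpha$.
\end{proof}

\section{Proof of the Franchetta theorems for the generic curve}
\label{Section: Franchetta}

This last section is devoted to Theorem \ref{Franchetta}. Fix $g\ge3$, let $C$ be the generic curve over $K=\CC(M_g)$, and put $F=K(C)=\CC(M_{g,1})$. The strong Franchetta theorem \cite{Mes}, \cite[Theorem 5.1]{Sch} states that
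\begin{equation}
\label{strong}
\Pic(C)=\Pic_{C/K}(K)=\ZZ\cdot K_C.
\end{equation}

\begin{proof}[Proof of Theorem \ref{Franchetta}(1)]
The surface $S=(C\times_KC)\setminus\Delta$ is the generic fiber of $\cM_{g,2,\CC}\to\cM_{g,\CC}$. Hence $\CH^2(\cM_{g,2,\CC})\to\CH^2(S)$ is surjective. Theorem \ref{main} applies to $\cM_{g,2}$ for $6\le g\le14$. On $S$, the classes $\la_1$, $\la_2$ and $\nu$ vanish, and $\psi_i$ is the pullback of $K_C$ from the $i$-th factor. So $\CH^2(S)$ is generated by $\psi_1\psi_2$.

By the localization sequence and \eqref{strong}, the group $\CH_0(C\times_KC)$ is generated by $K_C\times K_C$ and $\Delta_*K_C$. These cycles have degrees $(2g-2)^2$ and $2g-2$. Any relation between them is therefore a multiple of $K_C\times K_C-(2g-2)\Delta_*K_C$. This cycle has infinite order for $g\ge4$, by \cite{GG1} or \cite{Yin}.
\end{proof}

For part (2), note that $K$ is algebraically closed in $F$. By a theorem of Suslin \cite{Sus}, this implies that $K_2(K)\to K_2(F)$ is injective. Put
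$$Q:=H^0(C,\cK_2)/K_2(K).$$
We study $Q$ by means of three lemmas.

\begin{lemma}
\label{torsion-free}
The group $Q$ is torsion-free.
\end{lemma}

\begin{proof}
Suppose that $\xi\in H^0(C,\cK_2)$ and $m\xi=\alpha\in K_2(K)$. Fix a primitive $m$-th root of unity $\zeta$. It gives an isomorphism $K_2(K)/m\cong\Br(K)[m]$ \cite{MS}, and the class of $\alpha$ lies in the kernel of $\Br(K)\to\Br(F)$. This kernel is the cokernel of $\Pic(C)\to\Pic_{C/K}(K)$, which is zero by \eqref{strong}. So $\alpha=m\beta$ for some $\beta\in K_2(K)$.

By \cite{Sus}, every $m$-torsion element of $K_2(F)$ has the form $\{\zeta,f\}$ with $f\in F^\times$. Write $\xi-\beta=\{\zeta,f\}$. Its tame symbols on $C$ are trivial, so $\dv f=mD$ for a divisor $D$. By \eqref{strong}, $\Pic(C)$ is torsion-free, so $D=\dv h$. Then $f=ah^m$ with $a\in K^\times$, and $\xi=\beta+\{\zeta,a\}\in K_2(K)$.
\end{proof}

The second lemma is the infinitesimal computation behind the results of \cite{Col,GG2}. We include its proof.

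\begin{lemma}
\label{forms}
Let $B\subset M_g$ be a dense open set of curves without automorphisms, and let $\pi:\cC\to B$ be the universal curve. Then every regular $2$-form on $\cC$ is the pullback of a $2$-form on $B$.
\end{lemma}

\begin{proof}
Consider the exact sequence
$$0\to\pi^*\Om_B^2\to\Om^2_\cC\to\pi^*\Om^1_B\otimes\om_\pi\to0.$$
Restrict it to a fiber $C_b$, and put $V=T_bB=H^1(C_b,T_{C_b})$. It suffices to show that the connecting map
$$\Hom(V,H^0(C_b,\om))\to\Hom(\wedge^2V,H^1(C_b,\cO))$$
is injective for every $b$. Up to sign, it sends $\varphi$ to the map $u\wedge v\mapsto u\cdot\varphi(v)-v\cdot\varphi(u)$.

For each $p\in C_b$, choose a local coordinate at $p$. Evaluation at $p$ then defines elements $u_p\in H^0(\om^{\otimes2})^\vee=V$ and $e_p\in H^0(\om)^\vee=H^1(\cO)$. They satisfy $u_p\cdot s=s(p)e_p$ for $s\in H^0(\om)$. If $\varphi$ lies in the kernel, we get
$$\varphi(u_q)(p)\,e_p=\varphi(u_p)(q)\,e_q\qquad\text{for all }p,q\in C_b.$$
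Since $C_b$ is not hyperelliptic, $e_p$ and $e_q$ are linearly independent for $p\ne q$. So $\varphi(u_q)$ vanishes at every $p\ne q$, and hence is zero. The elements $u_q$ span $V$, so $\varphi=0$.
\end{proof}

For a field $E\supset\CC$, let $\dlog:K_2(E)\to\Om^2_{E/\CC}$ be the homomorphism sending $\{a,b\}$ to $\frac{da}a\wedge\frac{db}b$.

\begin{lemma}
\label{dlog}
Let $X$ be a smooth projective complex variety of dimension $d\ge2$ with $H^1(X,\QQ)=0$. Let $\xi\in K_2(\CC(X))$ satisfy $\dlog\xi=0$. Then some positive multiple of $\xi$ has the form
$$\xi_0+\sum_{i=1}^s\{c_i,f_i\},$$
where $\xi_0\in H^0(X,\cK_2)$, $f_i\in\CC(X)^\times$, and $c_1,\dots,c_s\in\CC^\times$ are multiplicatively independent.
\end{lemma}

\begin{proof}
For a prime divisor $D\subset X$, let $\partial_D\xi\in\CC(D)^\times$ be the tame symbol. Up to sign, its logarithmic derivative is the residue of $\dlog\xi$ along $D$. So $\partial_D\xi\in\CC^\times$, and it equals $1$ for all but finitely many $D$. After replacing $\xi$ by a multiple, we may assume that these constants generate a free abelian group, with basis $c_1,\dots,c_s$. Define divisors $D_1,\dots,D_s$ by
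$$\partial_D\xi=\prod_ic_i^{\operatorname{mult}_D(D_i)}.$$

Write $\xi$ as a sum of symbols, and let $\Sigma$ be the union of the zeros and poles of their entries. Let $Z$ be a general complete intersection of $d-1$ very ample divisors. It is a smooth curve that meets $\Sigma$ transversally at smooth points. Restricting the symbols gives an element of $K_2(\CC(Z))$, whose tame symbol at each point of $Z\cap D$ is $\partial_D\xi$ for every component $D$ of $\Sigma$. Weil reciprocity yields $\prod c_i^{D_i\cdot Z}=1$, so $D_i\cdot Z=0$ for every $i$.

By multilinearity, $D_i\cdot H^{d-1}=D_i^2\cdot H^{d-2}=0$ for any ample divisor $H$. The Hodge index theorem shows that $D_i$ is numerically trivial. Since $H^1(X,\QQ)=0$, it is torsion in $\Pic(X)$. Replacing $\xi$ by a further multiple, we may assume $D_i=\dv f_i$. After inverting the $f_i$ if necessary, $\xi-\sum\{c_i,f_i\}$ has trivial tame symbols on $X$.
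\end{proof}

\begin{proof}[Proof of Theorem \ref{Franchetta}(2)]
Take $\cC\to B$ as in Lemma \ref{forms}, and let $X$ be a smooth projective compactification of $\cC$. By (Y4), a smooth compactification of $Y_{g,1,\CC}$ is stably birational to $X$. Mapping class groups of genus at least $3$ are perfect, so $H^1(Y_{g,1}(\CC),\QQ)=0$. Hence $H^1(X,\QQ)=0$.

We claim that the cokernel of $H^0(X,\cK_2)\to Q$ is torsion. Let $\xi\in H^0(C,\cK_2)$. Its tame symbols on $\cC$ are supported on finitely many divisors, none of which dominates $B$. So after shrinking $B$, we have $\xi\in H^0(\cC,\cK_2)$. The kernel of the tame symbol of a discrete valuation is generated by symbols of units. Thus $\dlog\xi$ is regular in codimension one on $\cC$, and hence everywhere. By Lemma \ref{forms}, $\dlog\xi=\pi^*\eta$ for some $\eta\in\Om^2_{K/\CC}$.

Choose a closed point $x\in C$, with residue field $L$ of degree $e$ over $K$. Write $\xi=\sum\{u_j,v_j\}$ with $u_j,v_j$ units at $x$, and put $\xi_x=\sum\{u_j(x),v_j(x)\}\in K_2(L)$. Then $\dlog\xi_x$ is the image of $\eta$ in $\Om^2_{L/\CC}$. Over a Galois closure of $L$, the norm $N_{L/K}\xi_x$ becomes the sum of the $e$ conjugates of $\xi_x$. Hence $\dlog N_{L/K}\xi_x=e\eta$. So the element
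$$\xi':=e\xi-N_{L/K}\xi_x\in H^0(C,\cK_2)$$
satisfies $\dlog\xi'=0$.

By Lemma \ref{dlog}, a positive multiple of $\xi'$ equals $\xi_0+\sum\{c_i,f_i\}$. Both $\xi'$ and $\xi_0$ have trivial tame symbols on $C$. So $\prod c_i^{\operatorname{ord}_yf_i}=1$ for every closed point $y\in C$. As the $c_i$ are independent, each $f_i$ has no zeros or poles on $C$, and therefore lies in $K^\times$. Thus a positive multiple of $\xi$ is congruent to $\xi_0$ modulo $K_2(K)$, as claimed.

By \cite[Theorem 1.8]{CR}, the group $H^0(X,\cK_2)$ of a smooth projective complex variety has a divisible subgroup of finite index. By the claim, $Q$ has a divisible subgroup with torsion quotient. A divisible subgroup is a direct summand, and $Q$ is torsion-free by Lemma \ref{torsion-free}. So $Q$ is uniquely divisible for every $g\ge3$.

Now suppose that $g\le14$. Then $X$ is unirational \cite[Theorem 1.1 and Table 1]{KT}. Let $\delta\in X(F)$ be the generic point, and let $o\in X(\CC)$. By \cite[Proposition 1]{BS}, the class $\delta-o\in\CH_0(X_F)$ is torsion. Evaluation at closed points followed by the norm defines a pairing
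$$H^0(X,\cK_2)\times\CH_0(X_F)\to K_2(F);$$
see \cite{Mer}. It sends $(\xi_0,\delta-o)$ to $\xi_0-\xi_0(o)$, where $\xi_0(o)\in K_2(\CC)$. Hence the image of $H^0(X,\cK_2)$ in $Q$ is torsion. By the claim, $Q$ is torsion, so $Q=0$ by Lemma \ref{torsion-free}.
\end{proof}

\end{document}
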